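\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\law}{\operatorname{law}}

\title{$L^1$-Ergodic theory of semisimple Lie groups and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ball averages on a semisimple Lie group without compact
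factors converge almost everywhere, for every ergodic action and every
integrable function, if and only if the group has Kazhdan's property (T).
For a single action a spectral gap is sufficient, and it gives a maximal
inequality of weak type $(1,1)$. The same criterion holds for lattices in
simple Lie groups.
\end{abstract}

\section{Introduction}

This paper deals with the ball averages
\[
 \pi(\beta_r)f(\omega)=\frac1{\vol B_r}\int_{B_r}f(g^{-1}\omega)\,dg,
 \qquad B_r=\{g\in G: d(o,go)\le r\},
\]
of a function $f$ that is merely integrable. Here
\begin{itemize}
\item[(i)] $X$ is a symmetric space of non-compact type with base point $o$,
and $G=\mathrm{Isom}^0(X)$,
\item[(ii)] $G$ acts ergodically on a standard probability space
$(\Omega,\mu)$ and preserves $\mu$.
\end{itemize}

For actions of $\R^n$, Wiener \cite{Wi} proved that ball averages converge
almost everywhere for all $f\in L^1$. The usual proof transfers the
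Hardy--Littlewood inequality from the group to the action. Str\"omberg
\cite{St} showed that the weak $(1,1)$ inequality remains true on $X$ itself,
but $G$ is not amenable and the transfer breaks down. Spectral methods led Nevo
and Stein \cite{NS} in rank one, and Margulis, Nevo and Stein in general, to the
following result.

\begin{theorem}[\cite{MNS}]
If $1<p<\infty$ and $f\in L^p(\Omega)$, then $\pi(\beta_r)f\to\int f\,d\mu$
almost everywhere as $r\to\infty$.
\end{theorem}

The case $p=1$ was left open; see the survey \cite{Ne}. For free groups and for
groups of rank one the class $L\log L$ has been reached \cite{Bu,BN}. In the
other direction, Tao \cite{Ta} adapted an example of Ornstein \cite{Or} to show
that the $L^1$-theorem fails for the free group, and Bowen and Burton \cite{BB}
showed that it fails for $\mathrm{PSL}_2(\R)$. As far as we know, the question
has not been decided for any other simple Lie algebra, and no positive case was
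known.

We decide it for every $X$:
\begin{quote}\emph{The pointwise ergodic theorem for balls holds in $L^1$ for all
ergodic actions of $G$ if and only if $G$ has property \textup{(T)}.}\end{quote}
Thus it holds for all simple groups of higher rank and for the isometry groups of
the quaternionic hyperbolic spaces of quaternionic dimension at least two and of
the Cayley plane. It fails as soon as $X$ has a real or complex hyperbolic factor.

Our starting point is a construction of Weber \cite[Proposition 3.4]{We}. In a
cusp with height coordinate $y$ he uses the functions
\begin{equation}\label{weber}
 \psi(y/r_n)\,e^{(2\|\rho\|/p+is)y},\qquad r_n\to\infty,
\end{equation}
to show that a parabola lies in the $L^p$-spectrum of the Laplacian. For $p=1$
the exponential cancels the volume density, and the parabola is tangent to the
imaginary axis at $0$. Averaging then acts on the slowly varying profile $\psi$
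by translation. A cusp can therefore store mass on a set of very small measure
and release it at a prescribed time. The ergodic theorem depends on what happens
to the mass after its release.

In Section \ref{gap} we show that under a spectral gap each piece of mass can make
the averages large only for a bounded time, in a summed sense. We move the mass
outwards along horospheres and stop it where its density is low. This stopping
rule is a variant of the filling scheme of Chacon and Ornstein \cite{CO}.
Non-backtracking and horospherical descriptions of spheres were used in
\cite{Bu,BN}, and expansion was used for the maximal inequality on a tree in
\cite{NT}.

In Section \ref{nogap} we place the functions \eqref{weber} in the cusps of a long
cyclic covering. In the limit the ball averages solve the heat equation on a
circle with an arbitrary non-negative source, and this produces divergence. The
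recursion that selects the source is Tao's \cite{Ta}, and cusps of surfaces
already serve as a delay in \cite{BB}. The scaling limit replaces their gluing
constructions. Section \ref{lattices} carries both results over to lattices.

\section{Preliminaries}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Symmetric spaces}

Let $K$ be the stabilizer of $o$ and $m_K$ its Haar probability measure. We fix an
Iwasawa decomposition $G=N\exp(\fa)K$, with open Weyl chamber $\fa^+$ and half
sum of positive roots $\rho$. We put $\ell=\dim\fa$ and $h=2\|\rho\|$, and we let
$H_0\in\fa^+$ be the unit vector with $2\rho=h\langle H_0,\cdot\rangle$. The Haar
measure of $N$ satisfies
\begin{equation}\label{scale}
 m_N(e^{-H}Se^{H})=e^{-2\rho(H)}m_N(S),\qquad S\subset N,\ H\in\fa .
\end{equation}

The Cartan projection $\kappa:G\to\overline{\fa^+}$ is defined by
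$g\in Ke^{\kappa(g)}K$. With $|g|=|\kappa(g)|=d(o,go)$ we have
\begin{equation}\label{lip}
 |\kappa(g_1gg_2)-\kappa(g)|\le|g_1|+|g_2| .
\end{equation}
The image of Haar measure under $\kappa$ has density
$c\prod_{\alpha>0}\sinh^{m_\alpha}\alpha(H)\le Ce^{2\rho(H)}$, see \cite{He}.
Put $D_R(H)=\{g:|\kappa(g)-H|\le R\}$. This bound and Laplace's method give
\begin{equation}\label{vol}
 \vol D_R(H)\le C_R\,e^{2\rho(H)},\qquad
 \vol B_r\sim c\,r^{(\ell-1)/2}e^{hr}\quad(r\to\infty).
\end{equation}
Let $\beta_r$ be the uniform probability measure on $B_r$, and write
$t(g)=\langle\kappa(g),H_0\rangle$. For $r\ge1$, $g\in B_r$ and $\delta>0$ we obtain
\begin{equation}\label{conc}
 |\kappa(g)-rH_0|^2\le 2r\,(r-t(g)),\qquad
 \beta_r\{t<(1-\delta)r\}\le Cr^{\ell}e^{-h\delta r}.
\end{equation}
In particular $\kappa(g)/r\to H_0$ in $\beta_r$-probability.

\subsection{Spectral gap}

We write $\pi(g)f(\omega)=f(g^{-1}\omega)$, and $\pi(\nu)=\int\pi(g)\,d\nu(g)$ for a
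finite measure $\nu$ on $G$. If $f\in L^1(\Omega)$, then $\pi(\beta_r)f(\omega)$ is
continuous in $r$ for almost every $\omega$. Let $\pi_0$ be the restriction of
$\pi$ to the functions of mean zero in $L^2(\Omega)$.

\begin{definition}
The action has a \emph{spectral gap} if $\pi_0$ has no almost invariant vectors.
\end{definition}

If $G$ has property (T), every ergodic action has a spectral gap. By the theorems
of Kazhdan and Kostant, $G$ has property (T) if and only if no irreducible factor
of $X$ is a real or complex hyperbolic space \cite{BHV}.

\begin{lemma}\label{decay}
Let $\sigma_H=m_K*\delta_{e^H}*m_K$. If the action has a spectral gap, then
\[
 \|\pi_0(\sigma_H)\|\le C\exp\bigl(-c\min_{\alpha>0}\alpha(H)\bigr),
 \qquad H\in\overline{\fa^+}.
\]
\end{lemma}

\begin{proof}
For a unitary representation of a simple group without almost invariant vectors,
the norm of $\sigma_H$ is at most $Ce^{-c|H|}$; see \cite{Co} and
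\cite[Chapter 5]{GN}. In general write $G=G_1\times\dots\times G_d$ with simple
factors. Let $T_i$ be the square of the average over the unit ball of $G_i$, acting
on the space $\mathcal H$ of $K$-fixed vectors of $\pi_0$. The $T_i$ are commuting
positive contractions, and $\vartheta=\|T_1\cdots T_d\|<1$ by the spectral gap.
Hence $\mathcal H$ is an orthogonal sum of joint spectral subspaces $\mathcal H_i$
with $T_i\le\vartheta^{1/d}$ on $\mathcal H_i$.

Bi-$K$-invariant measures commute, so they preserve each $\mathcal H_i$. It follows
that $\mathcal H_i$ is the whole space of $(K\cap G_i)$-fixed vectors in the
representation of $G_i$ that it generates. That representation has therefore no
almost invariant vectors, and the estimate for $G_i$ applies on $\mathcal H_i$.
\end{proof}

\subsection{Horocyclic coordinates in rank one}\label{horo}

In this subsection $\ell=1$. The height function on $X$ is
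$y(ne^{sH_0}o)=s+\mathrm{const}$. The volume element is a multiple of
$e^{-hy}\,dn\,dy$, and the positive Laplacian acts on functions of $y$ as
$-\partial_y^2+h\partial_y$. The computation of \cite{We} for $p=1$ reads
\begin{equation}\label{drift}
 \Delta\bigl(e^{hy}F(y)\bigr)=-e^{hy}\bigl(F''+hF'\bigr)(y).
\end{equation}
A bi-$K$-invariant probability measure $\nu$ acts on functions on $X$ by
$\pi(\nu)w(go)=\int w(gg'o)\,d\nu(g')$. For $\Gamma$-invariant functions this agrees
with the previous notation for the action of $G$ on $\Gamma\backslash G$.

\begin{lemma}\label{abel}
There is a probability measure $\hat\nu$ on $\R$ such that
\[
 \pi(\nu)\bigl(e^{hy}F(y)\bigr)=e^{hy}\int F(y+v)\,d\hat\nu(v),\qquad F\in L^1(\R).
\]
For the heat operator $e^{-t\Delta}$ it is the normal law with mean $ht$ and
variance $2t$. If $|g|/r\to1$ in $\nu_r$-probability, then $v/r\to1$ in
$\hat\nu_r$-probability.
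\end{lemma}

\begin{proof}
The group $N\exp\fa$ is transitive on $X$ and changes $y$ by constants. So the law
of the height increment $v$ under $\nu$ does not depend on the starting point. Let
$\hat\nu$ be $e^{hv}$ times this law. It has mass one because $e^{hy}$ is harmonic.
The second assertion follows from \eqref{drift}.

For the sphere of radius $r$ we have $v\le r$, and $\int e^{-hv/2}d\hat\nu$ is
Harish-Chandra's spherical function $\Xi(r)\le C(1+r)e^{-hr/2}$. Hence
$\hat\nu\{v\le(1-\delta)r\}\le C(1+r)e^{-h\delta r/2}$. Every $\nu_r$ is a mixture of
spheres, and the last assertion follows.
\end{proof}

\section{Actions with a spectral gap}\label{gap}

In this section $X$ has arbitrary rank. The goal is the following theorem.

\begin{theorem}\label{positive}
Suppose that the action of $G$ on $(\Omega,\mu)$ has a spectral gap. Then there is
a constant $C$ such that for all $f\in L^1(\Omega)$ and $\lambda>0$
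\[
 \mu\Bigl\{\sup_{r\ge1}|\pi(\beta_r)f|>\lambda\Bigr\}\le\frac C\lambda\,\|f\|_1 .
\]
Moreover, $\pi(\beta_r)f\to\int f\,d\mu$ almost everywhere as $r\to\infty$.
\end{theorem}

We begin with the stopping argument, which uses nothing about the structure of $G$.

\begin{lemma}\label{stop}
Let $Y_1,Y_2,\dots$ be random elements of $G$, and let $\tau_1,\tau_2,\dots$ be finite
positive measures on $G$. Assume that for $m<n$ the conditional law of
$Y_nY_m^{-1}$ given $Y_1,\dots,Y_m$ is at most $\tau_{n-m}$, and that
\[
 C_1=\sup_k\tau_k(G)<\infty,\qquad C_2=\sum_k\|\pi_0(\tau_k)\|<\infty .
\]
Put $A_n=\pi(\law Y_n)$. Then for $0\le f\in L^1(\Omega)$ and $\lambda>\|f\|_1$,
\[
 \sum_{n\ge1}\mu\{A_nf>(C_1+2)\lambda\}\le(1+C_2^2)\,\frac{\|f\|_1}{\lambda}.
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $f$ is a bounded Borel function. Starting
from $w_1=1$, define recursively
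\[
 f_n=\E\bigl[\pi(Y_n)(w_nf)\bigr],\qquad
 \chi_n=\min\{1,\lambda/f_n\},\qquad
 w_{n+1}(\omega)=w_n(\omega)\bigl(1-\chi_n(Y_n\omega)\bigr).
\]
The functions $f_n$ and $\chi_n$ are deterministic, and $w_{n+1}:\Omega\to[0,1]$
depends only on $Y_1,\dots,Y_n$. One may think of $w_n(\omega)$ as the fraction of the
mass started at $\omega$ that is still moving at time $n$.

The mass stopped at time $m$ is $d_m=(w_m-w_{m+1})f$. Since
$\pi(Y_m)d_m=\chi_m\cdot\pi(Y_m)(w_mf)$, we have
\[
 g_m:=\E\bigl[\pi(Y_m)d_m\bigr]=\chi_mf_m=\min\{f_m,\lambda\}.
\]
From $\sum_md_m\le f$ and the invariance of $\mu$ we get $\sum_m\|g_m\|_1\le\|f\|_1$.
Therefore
\begin{equation}\label{two}
 \sum_n\mu\{f_n>\lambda\}\le\frac{\|f\|_1}\lambda,\qquad
 \sum_m\|g_m\|_2^2\le\lambda\|f\|_1 .
\end{equation}

Now $f=w_nf+\sum_{m<n}d_m$, and $\pi(Y_n)d_m=\pi(Y_nY_m^{-1})\pi(Y_m)d_m$. The function
$\pi(Y_m)d_m$ is non-negative and is determined by $Y_1,\dots,Y_m$. Conditioning on
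these variables gives
\[
 A_nf\le f_n+\sum_{m<n}\pi(\tau_{n-m})g_m\le f_n+C_1\|f\|_1+R_n,
\]
where $R_n=\sum_{m<n}\pi_0(\tau_{n-m})\bigl(g_m-\int g_m\,d\mu\bigr)$. Young's inequality
for sequences and \eqref{two} yield $\sum_n\|R_n\|_2^2\le C_2^2\lambda\|f\|_1$. Hence
$\sum_n\mu\{R_n>\lambda\}\le C_2^2\|f\|_1/\lambda$. Together with the first part of
\eqref{two} this proves the lemma.
\end{proof}

Fix a non-empty bounded open set $N_0\subset N$.

\begin{lemma}\label{dens}
Let $R\ge2$. Let $b,u,k$ be independent, where $b$ has law $\beta_R$, $u$ is uniform in
a left translate of $N_0$ in $N$, and $k$ has law $m_K$. The following hold with
constants depending only on $X$, $R$ and $N_0$.
\begin{itemize}
\item[\textup{(a)}] For $H\in\fa$, the density of $be^Hu$ is at most $Ce^{-2\rho(H)}$.
\item[\textup{(b)}] For $z\in G$, the density of $bzk$ at $g$ is at least
$ce^{-2\rho(\kappa(g))}$ whenever $|\kappa(g)-\kappa(z)|\le R-2$.
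\end{itemize}
\end{lemma}

\begin{proof}
(a) The density at $g$ is $\Pb(gu^{-1}e^{-H}\in B_R)/\vol B_R$. If two elements $u,u'$ of
$N$ satisfy this condition, then $e^Hu'u^{-1}e^{-H}\in N\cap B_{2R}$. So all of them lie
in one right translate of $e^{-H}(N\cap B_{2R})e^H$, and \eqref{scale} applies.

(b) The density is $p_R(g,z)=m_K\{k:gkz^{-1}\in B_R\}/\vol B_R$. It depends only on
$\kappa(g)$ and $\kappa(z)$. Put $H=\kappa(g)$. The probability density $p_1(\cdot,e^H)$ is
supported in $D_1(H)$. By \eqref{vol} there is an $H'$ with $|H'-H|\le1$ and
$p_1(e^{H'},e^H)\ge ce^{-2\rho(H)}$. It follows that
\[
 m_K\{k:e^Hke^{-H}\in B_2\}\ge ce^{-2\rho(H)} .
\]
Every such $k$ satisfies $e^Hke^{-\kappa(z)}\in B_R$.
\end{proof}

Next we construct a process that dominates the ball averages. Its speed in the
direction $H_0$ is deterministic, because a ball is concentrated near its boundary.
In the transversal directions it diffuses.

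\begin{proposition}\label{process}
There are random elements $Y_n$ of $G$, bi-$K$-invariant positive measures $\tau_k$, a
finite positive measure $\varepsilon$ on $G$ and a number $L\ge1$ with the following
properties.
\begin{itemize}
\item[\textup{(1)}] For $m<n$, the conditional law of $Y_nY_m^{-1}$ given
$Y_1,\dots,Y_m$ is at most $\tau_{n-m}$.
\item[\textup{(2)}] We have $\tau_k(G)\le C$, and $\min_{\alpha>0}\alpha(\kappa(g))\ge ck-C$
on the support of $\tau_k$.
\item[\textup{(3)}] For $r\ge1$ and $n=\lceil r/L\rceil$ we have
$\beta_r\le C\sum_{j=1}^ne^{j-n}\law Y_j+\varepsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_{\ell-1}$ be an orthonormal basis of $H_0^\perp$. Choose $\eta\in(0,1)$
such that $H_0+\sum x_ie_i\in\fa^+$ whenever all $|x_i|\le\eta$, and put
$L=\max\{1,16/(h\eta^2)\}$. Let
\[
 \xi_j=L\Bigl(H_0+\eta\sum_i\pm e_i\Bigr),\qquad S_n=\xi_1+\dots+\xi_n,
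\]
with independent fair signs. If $\ell=1$, then $\xi_j=LH_0$. Let $u_1,u_2,\dots$ be
uniform in $N_0$, independent of each other and of the signs. Put $Z_0=1$, $S_0=0$ and
\[
 Z_n=e^{\xi_n}u_n\cdots e^{\xi_1}u_1 .
\]
For $0\le m<n$ we have
\begin{equation}\label{incr}
 Z_nZ_m^{-1}=e^{S_n-S_m}\,u_n'\cdots u_{m+2}'\,u_{m+1},\qquad
 u_j'=e^{-(S_{j-1}-S_m)}u_j\,e^{S_{j-1}-S_m}.
\end{equation}
The $\xi_j$ lie in a compact subset of $\fa^+$, so $|u_j'|\le Ce^{-c(j-m)}$. Hence
$|u_n'\cdots u'_{m+2}u_{m+1}|\le s_0$ for a deterministic constant $s_0$.

Put $R=2+s_0+L\sqrt\ell$. Take $b_1,b_2,\dots$ with law $\beta_R$ and $k_0$ with law $m_K$,
all independent of each other and of the previous variables, and define
\[
 Y_n=b_nZ_nk_0 .
\]

\emph{Proof of (1) and (2).} We have $Y_nY_m^{-1}=b_nZ_nZ_m^{-1}b_m^{-1}$. Condition on all
variables except $b_n$ and $u_{m+1}$. This fixes $Y_1,\dots,Y_m$ and $H=S_n-S_m$. By
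\eqref{incr}, Lemma \ref{dens}(a) and unimodularity, the conditional density of
$Y_nY_m^{-1}$ is at most $Ce^{-2\rho(H)}$. By \eqref{lip} it is supported in $D_{R'}(H)$,
where $R'=2R+s_0$. Moreover $H$ is independent of $Y_1,\dots,Y_m$ and has the law of
$S_{n-m}$. So (1) holds for the measures $\tau_k$ with density
\[
 C\,\E\bigl[e^{-2\rho(S_k)}\,\mathbf 1_{D_{R'}(S_k)}\bigr].
\]
Property (2) follows from \eqref{vol} and the choice of $\eta$.

\emph{Proof of (3).} By \eqref{vol} we have $\beta_r\le C\beta_{Ln}$, so we may assume
$r=Ln$. The restriction of $\beta_{Ln}$ to $\{t<(1-\eta^2/8)Ln\}$ has a mass that is
summable in $n$, by \eqref{conc}. We put the sum of these restrictions into
$\varepsilon$.

Consider any other $g\in B_r$. Write $\kappa(g)=tH_0+v$ with $v\perp H_0$, and let
$j=\lceil t/L\rceil$. Then $n/2\le j\le n$, and \eqref{conc} gives
$|v|\le\eta r/2\le\eta Lj$. We can therefore choose integers $x_i\equiv j\pmod 2$ with
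$|x_i|\le j$ and $|x_i-v_i/(L\eta)|\le1$. Using \eqref{conc} again, and $r\le2Lj$, we find
\[
 \frac{|x|^2}{j}\le\frac{2|v|^2}{L^2\eta^2j}+2\ell
 \le\frac{8(r-t)}{L\eta^2}+2\ell\le\frac h2(r-t)+2\ell .
\]
By Stirling's formula, a sum of $j$ fair signs equals $x_i$ with probability at least
$cj^{-1/2}e^{-x_i^2/j}$. Hence
\[
 \Pb\Bigl(S_j=L\bigl(jH_0+\eta\textstyle\sum x_ie_i\bigr)\Bigr)
 \ge c\,n^{-(\ell-1)/2}e^{-h(r-t)/2}.
\]
On this event $|\kappa(Z_j)-\kappa(g)|\le s_0+L\sqrt\ell=R-2$. By Lemma \ref{dens}(b) and
\eqref{vol}, the density of $Y_j$ at $g$ is at least
\[
 c\,n^{-(\ell-1)/2}e^{-h(r-t)/2}e^{-ht}\ \ge\ \frac{c\,e^{h(r-t)/2}}{\vol B_r}
 \ \ge\ \frac{c\,e^{n-j}}{\vol B_r}.
\]
In the last step we used $r-t\ge L(n-j)$ and $hL\ge2$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
We may assume $f\ge0$. By Lemma \ref{decay} and property (2), the norms
$\|\pi_0(\tau_k)\|$ decay exponentially. So Lemma \ref{stop} applies to the process of
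Proposition \ref{process}. It gives
$\mu\{\sup_nA_nf>(C_1+2)\lambda\}\le(1+C_2^2)\|f\|_1/\lambda$ for $\lambda>\|f\|_1$. For the
other $\lambda$ this is trivial. By (3),
\[
 \sup_{r\ge1}\pi(\beta_r)f\le C\sup_nA_nf+\pi(\varepsilon)f,
\]
and $\pi(\varepsilon)$ is bounded on $L^1$. The maximal inequality follows.

Lemma \ref{decay} and \eqref{conc} show that $\|\pi_0(\beta_r)\|\le Ce^{-cr}$. If $f\ge0$ is
bounded, then $\pi(\beta_r)f\to\int f\,d\mu$ almost everywhere along $r\in\frac1m\mathbb N$,
for each $m$. The function $r\mapsto\vol(B_r)\,\pi(\beta_r)f$ is non-decreasing. By
\eqref{vol}, the upper and lower limits over all $r$ therefore differ from $\int f\,d\mu$
by a factor of at most $e^{h/m}$. Thus the averages converge for bounded $f$. The
maximal inequality extends this to $L^1$ by density.
\end{proof}

\begin{remark}
Lemma \ref{stop} holds for every locally compact second countable group. For a random
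walk with step law $\nu$ one can take $\tau_k=\nu^{*k}$. So $\pi(\nu)^nf$ converges almost
everywhere for all $f\in L^1$ if $\|\pi_0(\nu)\|<1$. For the non-backtracking walk on a free
group one can take twice the uniform measure on the sphere of radius $k$. Hence the
divergence found in \cite{Ta} cannot occur if the average over the generators and their
inverses has norm less than one on functions of mean zero.
\end{remark}

\section{Groups without property (T)}\label{nogap}

We now turn to the converse.

\begin{theorem}\label{negative}
If $G$ does not have property \textup{(T)}, there are an ergodic action of $G$ and a
function $0\le f\in L^1(\Omega)$ such that $\limsup_{r\to\infty}\pi(\beta_r)f=\infty$ almost
everywhere.
\end{theorem}

The space $X$ has a real or complex hyperbolic factor, and our action will factor
through its isometry group. Let $c_0>0$ be the length of the component of $H_0$ in this
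factor, and let $\nu_r$ be the image of $\beta_{r/c_0}$. Until the end of the proof, $X$,
$G$, $K$ and $h$ refer to the hyperbolic factor. We only use that $\nu_r$ is
bi-$K$-invariant and that, by \eqref{conc},
\begin{equation}\label{speed}
 |g|/r\to1\quad\text{in $\nu_r$-probability}.
\end{equation}

\begin{lemma}\label{lattice}
There are a torsion-free non-uniform lattice $\Gamma\subset G$, a cusp of
$M=\Gamma\backslash X$ with stabilizer $\Gamma_P$, a surjective homomorphism
$\phi:\Gamma\to\Z$ and a harmonic function $\Theta:X\to\R$ such that
\[
 \phi(\Gamma_P)=0,\qquad\Theta(\gamma x)=\Theta(x)+\phi(\gamma),\qquad|d\Theta|\in L^2(M).
\]
\end{lemma}

\begin{proof}
Suppose that a class $\phi$ is represented by a closed $L^2$-form on $M$. Subtracting its
projection onto the closure of $dC_c^\infty(M)$ gives a closed and coclosed $L^2$-form with
the same periods, and $\Theta$ can be taken to be a primitive on $X$. So it suffices to find
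a non-zero integral class that vanishes on one cusp group and has an $L^2$-representative.

For the hyperbolic plane let $M$ be a once punctured torus. For hyperbolic $3$-space let $M$
be the complement of a hyperbolic knot in the $3$-torus. Such a knot exists in every closed
orientable $3$-manifold, by \cite{My} and Thurston's hyperbolization theorem. Its cusp group
has cyclic image in $\Z^3$. In both cases there is a non-zero $\phi$ that vanishes on the only
cusp group, and it has a representative with compact support.

In the remaining cases $h>2\alpha(H_0)$, where $\alpha$ is the simple root. There is a
non-uniform arithmetic lattice $\Gamma_0$ with $b_1(\Gamma_0)>0$; see \cite{Mi,Lu} in the real
case and \cite{Sh,Wa} in the complex case. We may assume that $\Gamma_0$ is neat, so that its
cusp groups are lattices in conjugates of $N$. Let $\Gamma\subset\Gamma_0$ have finite index.
The restriction of a class in $H^1(\Gamma,\R)$ to a cusp group extends to a homomorphism
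$N\to\R$, whose differential has length $\mathrm{const}\cdot e^{\alpha(H_0)y}$. This is square
integrable against $e^{-hy}dy$. Thus every class has an $L^2$-representative.

It remains to make $b_1(\Gamma)$ larger than $\dim N\ge b_1(\Gamma_P)$. We use a known
commensurator argument (compare \cite{Ag,Ve}). Let $V\ne0$ be the space of closed and coclosed
$1$-forms on $X$ that are invariant under some subgroup of finite index in $\Gamma_0$ and square
integrable modulo that subgroup. The commensurator of $\Gamma_0$ is dense in $G$ and preserves
$V$. If $V$ were finite-dimensional, $G$ would act on it, and the kernel would contain a
lattice. Since $G$ is simple, the action would be trivial. But $X$ has no non-zero invariant
$1$-form, so $\dim V=\infty$. Finally, $V^\Gamma$ injects into $H^1(\Gamma,\R)$, because a harmonic
function of finite energy on a complete manifold of finite volume is constant.
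\end{proof}

Let $\Gamma_q=\phi^{-1}(q\Z)$ and $M_q=\Gamma_q\backslash X$. We normalize the volumes of $M$ and
$M_q$ to one. Let $y$ be the height function of the chosen cusp. By Section \ref{horo}, its
additive constant can be chosen so that
\begin{equation}\label{unfold}
 \int_M\sum_{\gamma\in\Gamma_P\backslash\Gamma}e^{hy(\gamma x)}F(y(\gamma x))\,dx=\int_\R F(y)\,dy,
 \qquad F\in L^1(\R).
\end{equation}
Put $\T=\R/\Z$. For $\psi\in C_c(\T\times(0,\infty))$ we define a function on $M_q$ by
\[
 f_{q,\psi}(x)=q^{-2}\sum_{\gamma\in\Gamma_P\backslash\Gamma}e^{hy(\gamma x)}\,
 \psi\Bigl(-\frac{\phi(\gamma)}q,\frac{y(\gamma x)}{q^2}\Bigr).
\]
For large $q$ it is supported in the $q$ cusps above the chosen one. In each of them it has the
form \eqref{weber} with $p=1$, $s=0$ and $r_n=q^2$. Averaging over $\Gamma/\Gamma_q$ and using
\eqref{unfold}, we get
\begin{equation}\label{mass}
 \int_{M_q}f_{q,\psi}=\frac1q\sum_{j=1}^q\int\psi(j/q,s)\,ds\ \longrightarrow\ \iint\psi .
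\end{equation}

Let $D=4\pi^2h^{-1}\int_M|d\Theta|^2>0$. Let $Q_t$ be the heat semigroup on $\T$ that multiplies
$e^{2\pi im\theta}$ by $e^{-Dm^2t}$. The solution of the heat equation with source $\psi$ is
\[
 U_\psi(\cdot,t)=\int_0^tQ_{t-s}\psi(\cdot,s)\,ds .
\]
Note that $\Theta/q$ defines a map $M_q\to\T$.

\begin{proposition}\label{limit}
For $\psi\in C_c(\T\times(0,\infty))$ and $t>0$, the functions
\[
 \pi(\nu_{tq^2})f_{q,\psi}-U_\psi(\Theta/q,\,t)
\]
on $M_q$ tend to zero in probability as $q\to\infty$.
\end{proposition}

\begin{proof}
Both terms are linear in $\psi$ and have $L^1$-norm at most $\int\max_\theta|\psi(\theta,s)|\,ds$.
By Fej\'er's theorem we may therefore assume $\psi(\theta,s)=e^{2\pi im\theta}F(s)$ with
$F\in C_c(0,\infty)$.

Put $\epsilon=2\pi m/q$. All functions $w$ below satisfy $w(\gamma x)=e^{i\epsilon\phi(\gamma)}w(x)$.
Thus $|w|$ is a function on $M$, and we write $\|w\|=\int_M|w|$. Bi-$K$-invariant probability
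measures are contractions for this norm. For $W\in L^1(\R)$ put
\[
 \cE_\epsilon W(x)=\sum_{\gamma\in\Gamma_P\backslash\Gamma}
 e^{-i\epsilon\phi(\gamma)}e^{hy(\gamma x)}W(y(\gamma x)),\qquad W_q(y)=q^{-2}W(y/q^2).
\]
Then $f_{q,\psi}=\cE_\epsilon F_q$. By \eqref{unfold} and Lemma \ref{abel},
\begin{equation}\label{eis}
 \|\cE_\epsilon W\|\le\|W\|_1,\qquad
 \pi(\nu)\cE_\epsilon W=\cE_\epsilon\Bigl(\int W(\cdot+v)\,d\hat\nu(v)\Bigr).
\end{equation}

\emph{Step 1: translation of the profile.} Let $W=F(\cdot+t)$. By \eqref{eis},
\[
 \|\pi(\nu_{tq^2})\cE_\epsilon F_q-\cE_\epsilon W_q\|
 \le\int\|F(\cdot+v/q^2)-F(\cdot+t)\|_1\,d\hat\nu_{tq^2}(v).
\]
This tends to zero by \eqref{speed} and Lemma \ref{abel}. We split $W=W^++W^-$ into its
restrictions to $[0,\infty)$ and $(-\infty,0)$.

\emph{Step 2: the mass that is still in the cusps.} The function $\cE_\epsilon W^+_q$ tends to
zero in probability. Indeed, the part of $W^+$ on $[0,\delta]$ contributes a norm of at most
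$\delta\|F\|_\infty$. The rest contributes a function supported in the image of the horoball
$\{y\ge\delta q^2\}$, whose volume in $M$ tends to zero.

\emph{Step 3: diffusion along the covering.} Put $P_s=e^{-sq^2\Delta/h}$. We claim that for $s>0$
\begin{equation}\label{clt}
 \|P_se^{i\epsilon\Theta}-e^{-Dm^2s}e^{i\epsilon\Theta}\|\to0 .
\end{equation}
Let $x_\tau$ be Brownian motion on $X$ with generator $-\Delta$. Then $\Theta(x_\tau)$ is a continuous
local martingale with quadratic variation $2\int_0^\tau|d\Theta|^2(x_{\tau'})\,d\tau'$. Brownian motion
on $M$ is ergodic. So for almost every starting point the quadratic variation is almost surely
asymptotic to $2\tau\int_M|d\Theta|^2$. The martingale central limit theorem gives
\[
 \E\exp\bigl(i\epsilon(\Theta(x_{sq^2/h})-\Theta(x_0))\bigr)\to e^{-Dm^2s},
\]
and \eqref{clt} follows by bounded convergence.

\emph{Step 4: the released mass.} For $J\in L^1(\R)$ write $\check J(y)=J(-y)$. We claim that if
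$J$ is supported in $[0,\infty)$, then
\begin{equation}\label{released}
 \Bigl\|\cE_\epsilon\check J_q-e^{i\epsilon\Theta}\int_0^\infty J(s)e^{-Dm^2s}\,ds\Bigr\|\to0 .
\end{equation}
By density we may assume $J\in C_c(0,\infty)$. Fix $\delta>0$. For any probability density $V$ on
$\R$, the function $e^{-\tau\Delta}\cE_0V$ tends to $1$ in $L^1(M)$ as $\tau\to\infty$. In view of
\eqref{eis}, we can thus choose $V$ with $\|\cE_0V-1\|<\delta$. By dominated convergence,
$e^{-i\epsilon\Theta}\cE_\epsilon V\to\cE_0V$ in $L^1(M)$. Hence
\begin{equation}\label{near}
 \|\cE_\epsilon V-e^{i\epsilon\Theta}\|<\delta\quad\text{for large }q.
\end{equation}
By \eqref{eis} and Lemma \ref{abel},
\[
 \int J(s)\,P_s\cE_\epsilon V\,ds=\cE_\epsilon\bigl(\check J^{(q)}\bigr)_q .
\]
Here $J^{(q)}$ is the density of the image of $J(s)\,ds$ under the random map
\[
 s\mapsto s+\sqrt{2s/h}\;\xi/q-\zeta/q^2,
\]
averaged over a standard normal variable $\xi$ and an independent variable $\zeta$ with density $V$.
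For fixed $\xi$ and $\zeta$ these maps tend to the identity in $C^1$ near the support of $J$.
Therefore $J^{(q)}\to J$ in $L^1$, by dominated convergence. Combining this with \eqref{near} and
\eqref{clt}, we see that the upper limit in \eqref{released} is at most $\delta\|J\|_1$. Since
$\delta$ is arbitrary, \eqref{released} holds.

Finally take $J(s)=F(t-s)$ for $s>0$ and $J=0$ otherwise. Then $\check J=W^-$, and the second term
in \eqref{released} is $U_\psi(\Theta/q,t)$. Steps 1, 2 and 4 prove the proposition.
\end{proof}

The next lemma is the Ornstein--Tao recursion \cite{Or,Ta}, written for the circle.

\begin{lemma}\label{circle}
For every $\delta>0$ there are $0\le\psi\in C_c(\T\times(0,\infty))$ and a finite set
$\mathcal T\subset(0,\infty)$ such that $\iint\psi<\delta$ and the open set
$\{\theta:\max_{t\in\mathcal T}U_\psi(\theta,t)>1\}$ has measure greater than $1-\delta$.
\end{lemma}

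\begin{proof}
We first allow bounded measurable sources $\psi\ge0$ with compact support in $\T\times(0,\infty)$.
Then $U_\psi$ is continuous. Call $a>0$ \emph{attainable} if for every $\delta>0$ there is such a
source with $\iint\psi=a$ and $\sup_tU_\psi(\theta,t)>1$ outside a set of measure less than $\delta$.
A source independent of $\theta$ shows that $3/2$ is attainable. We claim that if $a<2$ is
attainable, then so is $a-a^2/4$.

Given $\delta$, choose $\psi$ of mass $a$ and numbers $t_0,\eta>0$ such that
\[
 S=\{\theta:\max_{t\le t_0}U_\psi(\theta,t)>1+2\eta\}
\]
has measure greater than $1-\delta$. For an even integer $k$ put
$\psi_k(\theta,s)=k^2\psi(k\theta,k^2s)$, so that $U_{\psi_k}(\theta,t/k^2)=U_\psi(k\theta,t)$. Let $\psi'$
and $\psi''$ be the restrictions of $\psi_k$ to the half circles $I'=[0,\frac12)$ and
$I''=[\frac12,1)$. Each has mass $a/2$.

Call $\theta$ \emph{good} if $k\theta\in S$ and $\theta$ has distance at least $\delta$ from
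$\{0,\frac12\}$. The other points have measure less than $5\delta$. For good $\theta\in I'$ and $t\le t_0$,
\[
 U_{\psi''}(\theta,t/k^2)\le t_0\|\psi\|_\infty\sup_{\tau\le t_0/k^2}Q_\tau\mathbf 1_{I''}(\theta)<\eta
\]
if $k$ is large. Fix such a $k$. Then $\sup_tU_{\psi'}>1+\eta$ at the good points of $I'$, and in the
same way $\sup_tU_{\psi''}>1+\eta$ at the good points of $I''$.

As $t\to\infty$, the function $U_{\psi'}(\cdot,t)$ tends uniformly to $a/2$. Choose $s_1$ such that it
exceeds $a/2-(1-a/2)\eta$ for all $t\ge s_1$, and put
\[
 \tilde\psi(\theta,s)=\psi'(\theta,s)+(1-a/2)\,\psi''(\theta,s-s_1).
\]
Then $\sup_tU_{\tilde\psi}>1$ at every good point, and $\tilde\psi$ has mass $a-a^2/4$. This proves the
claim.

The iterates of $a\mapsto a-a^2/4$ starting from $3/2$ tend to zero, so arbitrarily small masses are
attainable. By continuity it suffices to take the supremum over rational times, and then, up to a set
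of small measure, over finitely many of them. Finally we mollify $\psi$. This preserves the mass, and
the corresponding functions $U_\psi$ converge pointwise by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Let $\Omega$ be the inverse limit of the probability spaces $\Gamma_q\backslash G$, where $q$ runs through
the powers of two. The action of $G$ on $\Omega$ is ergodic, being an inverse limit of transitive
actions. We regard functions on $M_q$ as functions on $\Omega$.

For $k\ge1$ take $\psi$ and $\mathcal T$ from Lemma \ref{circle} with $\delta=4^{-k}$. The distribution of
$\Theta/q$ on $\T$ is invariant under rotation by $1/q$, so it converges weakly to Lebesgue measure. By
\eqref{mass} and Proposition \ref{limit}, we can choose $q$ so large that $f_k=f_{q,\psi}\ge0$ satisfies
\[
 \|f_k\|_1<4^{-k},\qquad
 \mu\Bigl\{\max_{t\in\mathcal T}\pi(\nu_{tq^2})f_k>\tfrac12\Bigr\}>1-4^{-k},\qquad
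 q^2\min\mathcal T\ge k .
\]
The function $f=\sum_k2^kf_k$ is integrable. By the Borel--Cantelli lemma, at almost every point we have
$\sup_{r\ge k}\pi(\nu_r)f>2^{k-1}$ for all large $k$. Since $\pi(\nu_r)=\pi(\beta_{r/c_0})$, the theorem
follows.
\end{proof}

Theorems \ref{positive} and \ref{negative} combine to give the result announced in the introduction.

\begin{corollary}\label{main}
Let $X$ be any symmetric space of non-compact type and $G=\mathrm{Isom}^0(X)$. The following are
equivalent.
\begin{itemize}
\item[\textup{(1)}] $G$ has property \textup{(T)}.
\item[\textup{(2)}] For every ergodic action, $f\mapsto\sup_{r\ge1}|\pi(\beta_r)f|$ is of weak type $(1,1)$.
\item[\textup{(3)}] For every ergodic action and every $f\in L^1$, the averages $\pi(\beta_r)f$ converge
almost everywhere to $\int f\,d\mu$.
\end{itemize}
\end{corollary}

\begin{remark}
The corollary holds for every connected semisimple group with finite center and without compact
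factors. The center lies in $K$, so the ball averages only see the quotient of $\Omega$ by the center.
\end{remark}

\section{Lattices}\label{lattices}

We finish with averages over the lattice points in a ball.

\subsection{Definition}

Let $G=\mathrm{Isom}^0(X)$ be simple, let $\Lambda\subset G$ be a lattice, and put
$\Lambda_r=\Lambda\cap B_r$. For an ergodic measure preserving action of $\Lambda$ on $(\Omega,\mu)$ define
\[
 \mathcal A_rf(\omega)=\frac1{\#\Lambda_r}\sum_{\gamma\in\Lambda_r}f(\gamma\omega).
\]
We use two known facts, both contained in \cite{GN}. The quotient $\#\Lambda_r/\vol B_r$ has a finite
positive limit, and $\mathcal A_rf\to\int f\,d\mu$ almost everywhere if $f$ is bounded. Recall also that
$\Lambda$ has property (T) if and only if $G$ does \cite{BHV}.

\subsection{The ergodic theorem in $L^1$}

\begin{theorem}
The averages $\mathcal A_rf$ converge almost everywhere to $\int f\,d\mu$, for every ergodic action of
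$\Lambda$ and every $f\in L^1$, if and only if $\Lambda$ has property \textup{(T)}. In this case
$f\mapsto\sup_r|\mathcal A_rf|$ is of weak type $(1,1)$.
\end{theorem}

\begin{proof}
Fix an open neighbourhood $O\subset B_1$ of the identity that maps injectively to $G/\Lambda$.

Assume property (T). Following \cite{GN}, we use the induced ergodic action of $G$ on
$(G\times\Omega)/\Lambda$, where $[g\gamma,\omega]=[g,\gamma\omega]$. For $0\le f\in L^1(\Omega)$ put
$\tilde f[g,\omega]=f(\omega)$ if $g\in O$, and $\tilde f=0$ outside the image of $O\times\Omega$. For $g\in O$
we have
\[
 \vol(B_{r+2})\,\pi(\beta_{r+2})\tilde f[g,\omega]\ge\vol(O)\sum_{\gamma\in\Lambda_r}f(\gamma\omega).
\]
So the maximal inequality of Theorem \ref{positive} implies the one for $\mathcal A_r$. Convergence then
extends from bounded functions to $L^1$.

Now assume that property (T) fails, and take $\Omega$ and $f$ from Theorem \ref{negative}. By Moore's
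theorem $\Lambda$ acts ergodically on $\Omega$. Let $O'$ be the image of $O$ in $G/\Lambda$ and $a>0$ its
normalized measure. On $\Omega\times G/\Lambda$ consider
\[
 \Phi_r=\pi(\beta_r)(f\otimes\mathbf 1_{O'}).
\]
We have $\Phi_r(\omega,x)\le\pi(\beta_r)f(\omega)$, and the mean of $\Phi_r(\omega,\cdot)$ equals
$a\,\pi(\beta_r)f(\omega)$. Hence $\Phi_r(\omega,x)\ge\frac a2\pi(\beta_r)f(\omega)$ for a set of $x$ of measure
at least $a/2$. For almost every $\omega$ it follows that $\limsup_r\Phi_r(\omega,x)=\infty$ on a set of $x$
of measure at least $a/2$. By Fubini's theorem there is an $x=g\Lambda$ for which this holds on a set of
$\omega$ of positive measure.

The function $F(\omega)=\int_Of(z\omega)\,dz$ is integrable, and
\[
 \vol(B_r)\,\Phi_r(\omega,g\Lambda)\le\sum_{\gamma\in\Lambda_{r+1+|g|}}F(\gamma g^{-1}\omega).
\]
Thus $\limsup_r\mathcal A_rF=\infty$ on a set of positive measure.
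\end{proof}

For example, the $L^1$-theorem holds for $\mathrm{PSL}_n(\Z)$ exactly when $n\ge3$. All our statements
concern Riemannian balls. We have not treated balls defined by matrix norms.

\end{document}
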